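\documentclass[10pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\HH}{\mathbb H}
\newcommand{\Haus}{\mathscr H}
\newcommand{\PP}{\mathcal P}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathscr A}
\newcommand{\Haar}{\mathsf H}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{On the density and rectifiability of measures in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

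\begin{document}
\maketitle

\begin{quote}\footnotesize
\textsc{Abstract.} We prove that every Radon measure $\mu$ on a Carnot group has, at almost every point $x$, a finite density in the homogeneous dimension $q(x)$ of its decomposability bundle $V(\mu,x)$, and that its blow-ups converge to a multiple of the Haar measure of $V(\mu,x)$. Hence $\mu$ is absolutely continuous with respect to the Hausdorff measure of that dimension, and its part of positive density is rectifiable. The converse of Pansu's theorem corresponds to the case in which the bundle is the whole group. We deduce the sharp dimension bound and a rectifiability theorem for measures solving first order horizontal systems, and the rectifiability of PI spaces which embed in a Carnot group. The proof replaces projections and singular integrals by a monotonicity formula.

\medskip\noindent\textsc{Keywords:} Carnot groups, decomposability bundle, rectifiability, monotonicity formula, normal currents, Poincar\'e inequality.

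\medskip\noindent\textsc{MSC (2020):} 28A75, 49Q15, 53C17, 30L99.
\end{quote}

\section{Introduction}

A Radon measure on $\R^n$ with respect to which all Lipschitz functions are differentiable almost everywhere is absolutely continuous. This converse of Rademacher's theorem rests on two results. Alberti and Marchese \cite{AlbMar} attached to every measure $\mu$ its decomposability bundle $V(\mu,x)$, which is spanned by the directions of the curves into which pieces of $\mu$ can be decomposed, and showed that it governs the differentiability of Lipschitz functions. De Philippis and Rindler \cite{DPR} showed that $\mu$ is absolutely continuous where $V(\mu,x)=\R^n$. The intermediate dimensions are understood as well. Where the bundle has dimension $q$, one has $\mu\ll\Haus^q$, and the part of $\mu$ with positive upper $q$-density is rectifiable; see \cite{ADHR}, and \cite{BW,DGPR} for further developments. This is proved by projecting $\mu$ onto $q$-planes and applying the top dimensional theorem there.

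In a Carnot group $\GG$ the role of Rademacher's theorem is played by Pansu's theorem \cite{Pansu}. De Philippis, Marchese, Merlo, Pinamonti and Rindler \cite{DMMPR} constructed the decomposability bundle in this setting. Its values are homogeneous subgroups generated by horizontal vectors. They proved that Lipschitz maps are differentiable along it, and that $\mu$ is absolutely continuous where $V(\mu,x)=\GG$, which gave the converse of Pansu's theorem. De Philippis, Gervani, Massaccesi and Vittone \cite{DGMV} recently extended the latter step to general left-invariant operators.

These absolute continuity results concern the top dimension. They leave open the size and the shape of $\mu$ where $V(\mu,x)$ is a proper subgroup, and the Euclidean reduction to the top dimension is unavailable, because the projections do not exist. For example, the standard copy of the Heisenberg group $\HH^1$ inside $\HH^2$ has no complementary subgroup, and no homogeneous homomorphism maps $\HH^2$ onto it. Antonelli, Le Donne and Merlo \cite{ALM} characterised by Alberti representations the spaces which are covered by bi-Lipschitz images of subsets of one fixed Carnot group, but even smooth hypersurfaces of $\GG$ need not be of this kind \cite{ALD}.

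In this paper we treat all dimensions, in all Carnot groups. We write $T_{x,r}\mu$ for the image of $\mu$ under $y\mapsto\delta_{1/r}(x^{-1}y)$, and $\Haar_V$ for the Haar measure of a homogeneous subgroup $V$ which gives mass one to the unit ball.

\begin{theorem}\label{t:main}
Let $\mu$ be a Radon measure on a Carnot group $\GG$ and let $q(x)$ be the homogeneous dimension of $V(\mu,x)$. For $\mu$-almost every $x$ there is $\theta(x)\in[0,\infty)$ such that
\[
r^{-q(x)}\,T_{x,r}\mu\rightharpoonup\theta(x)\,\Haar_{V(\mu,x)}\qquad\text{as }r\to0 .
\]
In particular the density $\lim_{r\to0}r^{-q(x)}\mu(B(x,r))$ exists and is finite almost everywhere, and $\mu\res\{x:q(x)=q\}\ll\Haus^q$ for every $q$.
\end{theorem}

We call a measure \emph{$q$-rectifiable} if at almost every point its blow-ups, normalised by $r^{-q}$, converge to a Haar measure of a homogeneous subgroup. Such measures are $\mathscr P_q$-rectifiable in the sense of Antonelli and Merlo \cite{AM}. We say that a homogeneous subgroup $V$ is \emph{tangent} to a set $K$ at $x\in K$ if $\dist(x^{-1}y,V)=o(d(x,y))$ as $K\ni y\to x$.

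\begin{theorem}\label{t:rect}
In the setting of Theorem \ref{t:main}, let $E\subset\{x:q(x)=q\}$ be a Borel set. The following are equivalent:
\begin{itemize}
\item[(i)] $\theta>0$ at $\mu$-almost every point of $E$;
\item[(ii)] $\mu\res E$ is $q$-rectifiable;
\item[(iii)] $\mu\res E$ is concentrated on a set of $\sigma$-finite $\Haus^q$ measure;
\item[(iv)] $\mu$-almost all of $E$ is covered by countably many closed sets $K$ such that $V(\mu,x)$ is tangent to $K$ at $\mu$-almost every $x\in K\cap E$.
\end{itemize}
In this case $\mu\res E$ and $\Haus^q\res R$ are mutually absolutely continuous for some Borel set $R\subset E$.
\end{theorem}

In $\R^n$ a cone condition yields a Lipschitz parametrisation, and with it a control of the Hausdorff measure. In Carnot groups a cone condition need not even determine the dimension \cite{AY}, so the implication from (iv) to (i) needs a different argument.

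We give two applications. The first is the Carnot counterpart of the main results of \cite{ADHR} for operators of order one. Let $X_1,\dots,X_{n_1}$ be the left-invariant fields associated with a basis $\xi_1,\dots,\xi_{n_1}$ of the horizontal layer, and let $\A=\sum_jA_jX_j$, where the $A_j$ are constant $N\times N'$ matrices. For $v\in\R^{N'}$ let $V_\A(v)$ be the homogeneous subgroup generated by the vectors $\sum_j(A_jv)_i\,\xi_j$, $i=1,\dots,N$. Let $q_\A$ be the least homogeneous dimension of $V_\A(v)$ for $v\neq0$.

\begin{corollary}\label{c:pde}
Let $\boldsymbol\mu$ be an $\R^{N'}$-valued Radon measure such that $\A\boldsymbol\mu$ is a Radon measure. Then $|\boldsymbol\mu|\ll\Haus^{q_\A}$. The restriction of $|\boldsymbol\mu|$ to the set where its upper $q_\A$-density is positive is $q_\A$-rectifiable, with tangent group $V_\A\big(\frac{d\boldsymbol\mu}{d|\boldsymbol\mu|}(x)\big)$.
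\end{corollary}

The exponent is optimal for every $\A$, since $\A(v\,\Haar_{V_\A(v)})=0$. In Section \ref{s:proofs} we compute it for Rumin's normal currents of low codimension in Heisenberg groups.

The second application concerns PI spaces, that is, complete doubling metric measure spaces supporting a Poincar\'e inequality. A PI space which embeds bi-Lipschitzly in $\R^n$ is rectifiable \cite{Cheeger,DMR}. For embeddings in Carnot groups, David and Kinneberg \cite{DK} proved that the tangent sets are Carnot subgroups. We obtain the full conclusion, including the class of the measure.

\begin{corollary}\label{c:PI}
If a PI space embeds bi-Lipschitzly in a Carnot group, then the image of its measure is a finite sum of measures $\mu_q$, where $q$ is an integer, $\mu_q$ is $q$-rectifiable, and $\mu_q$ is mutually absolutely continuous with the restriction of $\Haus^q$ to a Borel set.
\end{corollary}

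We now describe the proof. By \cite{DMMPR} it suffices to study a measure $\lambda$ carrying divergence-free horizontal fields $\tau_i\lambda$. If the $\tau_i$ are constant, a suitably weighted density ratio of $\lambda$ is monotone in the radius, and its increments measure the distance of $\lambda$ from a coset, as in Allard's formula for varifolds \cite{All}. In general we freeze the $\tau_i$ at each scale, and two difficulties appear.

The first is that the frozen vectors are averages, and they may generate a larger subgroup than the $\tau_i(x)$ do. In Section \ref{s:kernels} we construct weights which depend smoothly on the frozen vectors and which do not refer to the subgroup they generate.

The second is that the error is linear in the oscillation of the $\tau_i$, and the oscillations at the various scales are only square summable. The main point of the paper is that a corrector can be added to the density ratio so that the linear part of the error becomes a horizontal divergence in the base point (Section \ref{s:mono}). Such terms behave like martingale differences, so their sum converges almost everywhere. One choice of the weight then gives the upper bound on the density (Section \ref{s:upper}), and the opposite choice gives the lower bound (Section \ref{s:lower}).

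For $V(\mu,x)=\GG$ this gives a proof of \cite[Proposition 7.4]{DMMPR} which uses neither fundamental solutions nor singular integrals. In $\R^n$, Gennaioli and Rindler \cite{GR} have recently replaced Fourier methods by the heat flow in a related problem. The martingale estimates of the appendix adapt the random cubes of \cite{NTV,HM}, and our oscillation coefficients are relatives of Tolsa's $\alpha$-numbers \cite{Tolsa}. We do not treat operators of higher order, nor the question raised in \cite{DMMPR} of the sharpness of the bundle for differentiability.

\section*{List of notations}

\begin{tabular}{lll}
$X_\xi$, $X^R_\xi$ & left- and right-invariant fields equal to $\xi$ at the origin & Section \ref{s:prel}\\
$\PP$, $V(c)$, $q(c)$ & $N$-tuples of horizontal vectors, generated subgroup, its dimension & Section \ref{s:prel}\\
$r_j$, $e_j$ & the scale $2^{-j}$ and the oscillation at that scale & Section \ref{s:prel}\\
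$m$, $t$, $I_c$ & transversal and tangential coordinates, integral over $\{m=0\}$ & Section \ref{s:kernels}\\
$\OO_1$, $\OO_2$ & kernels vanishing to first and second order on $\{m=0\}$ & Section \ref{s:kernels}\\
$\av{k}$, $[k]$ & rescaled integrals of $k$ against $\lambda$ and $(\tau-c)\lambda$ & Section \ref{s:mono}\\
$\omega_j$, $W_j$ & density ratio and corrected density ratio & Section \ref{s:mono}\\
$\alpha_j$, $\beta_j$ & flatness coefficients & Section \ref{s:mono}
\end{tabular}

\section{Notation and preliminaries}\label{s:prel}

\subsection{Carnot groups}

We identify $\GG$ with its Lie algebra $V_1\oplus\dots\oplus V_s\cong\R^n$ through the exponential map, so that $z^{-1}=-z$ and the Lebesgue measure is bi-invariant; see \cite{BLU}. For $r\neq0$ the automorphism $\delta_r$ multiplies $V_l$ by $r^l$. A function $k$ is \emph{even} if $k\circ\delta_{-1}=k$ and \emph{odd} if $k\circ\delta_{-1}=-k$. Homogeneous subgroups are the graded subalgebras $V$, and the homogeneous dimension of $V$ is $\sum_ll\dim(V\cap V_l)$. That of $\GG$ is denoted by $Q$.

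Open balls $B(x,r)$, Lipschitz constants and Hausdorff measures refer to the Carnot--Carath\'eodory distance $d$. The Lipschitz constant of a smooth function is the supremum of the norm of its horizontal gradient.

We write $X_\xi k(z)=\frac{d}{du}k(z\cdot u\xi)|_{u=0}$ and $X^R_\xi k(z)=\frac{d}{du}k(u\xi\cdot z)|_{u=0}$. These fields are divergence-free, and for $\xi\in V_1$ they exchange even and odd functions. With $\check k(z)=k(z^{-1})$ we have
\begin{equation}\label{e:inv}
X^R_\xi\check k=-(X_\xi k)\check{\ }.
\end{equation}

We shall use the following density theorems \cite[2.10.19]{Federer}. A Radon measure $\mu$ is absolutely continuous with respect to $\Haus^q$ on the set where its upper $q$-density is finite. On the set where this density is positive, $\Haus^q$ is $\sigma$-finite and absolutely continuous with respect to $\mu$. On the set where it is zero, $\mu$ vanishes on sets of $\sigma$-finite $\Haus^q$ measure.

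\subsection{The decomposability bundle and horizontal currents}

The decomposability bundle $V(\mu,\cdot)$ is the $\mu$-minimal Borel field of homogeneous subgroups with the following property. Whenever $\int\mu_u\,du\ll\mu$ and each $\mu_u$ is absolutely continuous with respect to the length on a Lipschitz curve fragment $\gamma_u$, the horizontal direction of $\gamma_u$ lies in $V(\mu,x)$ for $\mu_u$-almost every $x$ and almost every $u$. We need the following facts from \cite[Remark 3.1, Lemma 3.6, Propositions 3.9 and 5.4, Theorem 5.5]{DMMPR}.

\begin{theorem}\label{t:source}
The group $V(\mu,x)$ is generated by $V(\mu,x)\cap V_1$ for $\mu$-almost every $x$. If $\mu'\ll\mu$, then $V(\mu',\cdot)=V(\mu,\cdot)$ $\mu'$-almost everywhere. If $\mu$ has compact support and $\zeta$ is a bounded Borel map with $\zeta(x)\in V(\mu,x)\cap V_1$, then there is a $V_1$-valued Radon measure with zero horizontal divergence whose Radon--Nikod\'ym derivative with respect to $\mu$ is $\zeta$.
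\end{theorem}

Fix $N$ and let $\PP=V_1^N$. For $c=(c_1,\dots,c_N)\in\PP$ let $V(c)$ be the homogeneous subgroup generated by the $c_i$, and let $q(c)$ be its homogeneous dimension. For an $N$-tuple $a$ of smooth functions we write
\[
X_ca=\sum_iX_{c_i}a_i,\qquad X^R_ca=\sum_iX^R_{c_i}a_i,
\]
and we denote by $\nabla a$ the $\PP^*$-valued function $c'\mapsto X_{c'}a$. All the results of the introduction follow from the next statement.

\begin{theorem}\label{t:currents}
Let $\lambda$ be a Radon measure on $\GG$, let $\tau:\GG\to\PP$ be bounded and Borel, and suppose that for some $\R^N$-valued Radon measure $\sigma$
\begin{equation}\label{e:pde}
\int X_{\tau(x)}a(x)\,d\lambda(x)=-\int a\cdot d\sigma\qquad\text{for all }a\in C_c^\infty(\GG;\R^N).
\end{equation}
\begin{itemize}
\item[(i)] For $\lambda$-almost every $y$ there is $\theta(y)\in[0,\infty)$ with $r^{-q(\tau(y))}T_{y,r}\lambda\rightharpoonup\theta(y)\Haar_{V(\tau(y))}$ as $r\to0$.
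\item[(ii)] If $K$ is closed, then $\theta(y)>0$ for $\lambda$-almost every $y\in K$ at which $V(\tau(y))$ is tangent to $K$.
\end{itemize}
\end{theorem}

Multiplying $\lambda$ by a smooth cut-off function, we may and do assume that $\lambda$ and $\sigma$ have compact support. At the points where $\tau(y)=0$ the theorem is immediate. Indeed (i) holds with $\theta(y)=\lambda(\{y\})$, and (ii) concerns the countably many isolated points of $K$.

\subsection{Estimates for non-doubling measures}

Let $r_j=2^{-j}$. The next three lemmas hold for any finite measures $\lambda\ge0$ and $\sigma$ and any bounded Borel map $\tau$. They are proved in the appendix.

\begin{lemma}\label{l:leb}
If $g\in L^1(\lambda)$, then $\int_{B(y,r)}|g-g(y)|\,d\lambda=o(\lambda(B(y,5r)))$ as $r\to0$, for $\lambda$-almost every $y$.
\end{lemma}

\begin{lemma}\label{l:osc}
Given $\Lambda\ge5$, there are $A\ge5\Lambda$, $j_*\in\mathbb N$ and Borel functions $e_j:\supp\lambda\to[0,\infty)$, $j\ge j_*$, such that $\sum_j\int e_j^2\,d\lambda<\infty$ and the following holds. Let $y\in\supp\lambda$, $j\ge j_*$ and $\lambda_j=\lambda(B(y,Ar_j))$. Then
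\begin{equation}\label{e:sigma}
r_j|\sigma|(B(y,\Lambda r_j))\le e_j(y)^2\lambda_j,
\end{equation}
and there is $c_*=c_*(y,j)\in\PP$ such that for all $2^j$-Lipschitz functions $F_1,F_2$ supported in $B(y,\Lambda r_j)$
\begin{equation}\label{e:osc2}
\Big|\int F_1F_2\,(\tau-c_*)\,d\lambda\Big|\le e_j(y)\,\lambda_j^{1/2}\big(\|F_1\|_{L^2(\lambda)}+\|F_2\|_{L^2(\lambda)}\big).
\end{equation}
\end{lemma}

Taking for $F_2$ a cut-off function, we get for every Lipschitz function $F$ supported in $B(y,(\Lambda-2)r_j)$
\begin{equation}\label{e:osc1}
\Big|\int F\,(\tau-c_*)\,d\lambda\Big|\le C(\Lambda)\,e_j(y)\,\lambda_j\,r_j\Lip(F).
\end{equation}

\begin{lemma}\label{l:atoms}
Let $\iota>0$. For each $j\ge0$ let $\mathcal N_j$ be an $\iota r_j$-separated set. For $z\in\mathcal N_j$ let $g_{j,z}$ be a function supported in $B(z,r_j)$, with $|g_{j,z}|\le\varepsilon_{j,z}$ and $\Lip(g_{j,z})\le2^j\varepsilon_{j,z}$. If
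\[
\sum_{j,z}\varepsilon_{j,z}^2\,\lambda(B(z,3r_j))<\infty\qquad\text{and}\qquad\sum_{j,z}\Big|\int g_{j,z}\,d\lambda\Big|<\infty,
\]
then the series $\sum_j\big(\sum_zg_{j,z}\big)$ converges $\lambda$-almost everywhere.
\end{lemma}

\section{Kernels adapted to a family of horizontal vectors}\label{s:kernels}

The measure plays no role in this section. Fix $c^0\in\PP$ with $q:=q(c^0)\ge1$. Choose iterated brackets $Y_1(c),\dots,Y_\ell(c)$ of $c_1,\dots,c_N$, of length at least one, which form a basis of $V(c^0)$ when $c=c^0$. Complete them to a basis of $\GG$ by fixed vectors $v_\alpha\in V_{d_\alpha}$. Let $U$ be a closed ball centred at $c^0$, so small that these vectors form a basis for all $c\in U$. By the Baker--Campbell--Hausdorff formula,
\[
z=\Big(\sum_\alpha m_\alpha v_\alpha\Big)\cdot\Big(\sum_\nu t_\nu Y_\nu(c)\Big)
\]
defines global polynomial coordinates $m=m^c(z)$ and $t=t^c(z)$. They depend smoothly on $c$, have constant Jacobian and are homogeneous under the maps $\delta_r$. We write $\delta_rm$ and $\delta_rt$ for the induced actions. The set $\{m=0\}$ is the linear span of the $Y_\nu(c)$. It equals $V(c)$ if $q(c)=q$, but in general it is not a subgroup.

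A \emph{kernel} is a smooth function $k=k^c(z)$ on $U\times\GG$ with compact support. We set
\[
I_c(k)=\int_{\{m=0\}}k^c\,dt,\qquad Sk=2^q\,k\circ\delta_2 .
\]
Then $I_c(Sk)=I_c(\check k)=I_c(k)$, and $I_c(k)=0$ if $k$ is odd. Let $\OO_1$ be the class of kernels which vanish on $\{m=0\}$, and let $\OO_2$ be the class of finite sums of products of two elements of $\OO_1$. By Taylor's formula, $\OO_2$ consists of the kernels which are $O(|m|^2)$. Both classes are invariant under inversion and under $\delta_{-1}$, and $\partial_c\OO_2\subset\OO_1$. We use the same words for vector-valued kernels.

\begin{lemma}\label{l:tang}
If a kernel $k$ satisfies $\int k^c\,dt=0$ for all $m$ and $c$, then $k=X_ca$ for an $N$-tuple $a$ of kernels.
\end{lemma}

\begin{proof}
By the Poincar\'e lemma with compact supports, $k=\sum_\nu\partial_{t_\nu}g_\nu$ for some kernels $g_\nu$. Put $T=\sum t_\nu Y_\nu(c)$. At the point with coordinates $(m,t)$, the field $\partial_{t_\nu}$ agrees with the left-invariant field associated with $\sum_{i\ge0}(-\mathrm{ad}\,T)^iY_\nu(c)/(i+1)!$. Hence $\partial_{t_\nu}=\sum_w\gamma_wX_w$, where $w$ runs over finitely many iterated brackets of $c_1,\dots,c_N$ and the $\gamma_w$ are polynomials in $t$. The fields $\partial_{t_\nu}$ and $X_w$ are divergence-free, so $\sum_wX_w\gamma_w=0$. Therefore $\partial_{t_\nu}g_\nu=\sum_wX_w(\gamma_wg_\nu)$. Finally, each $X_w$ is a linear combination of non-empty products of the $X_{c_i}$.
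\end{proof}

Fix non-negative smooth functions $\kappa(t)$ and $\psi(m)$ with compact support, even in each variable, such that $\int\kappa=1$, $\kappa(0)>0$ and $\psi(0)=1$. Define the even kernels
\[
\varphi=\psi(m)\kappa(t),\qquad p=\big(\psi(m)-\psi(\delta_2m)\big)\kappa(t)\in\OO_2 .
\]
If $V(c^0)=\GG$, there are no variables $m$, and $\varphi=\kappa$, $p=0$.

\begin{lemma}\label{l:dec}
Let $k$ be a kernel.
\begin{itemize}
\item[(i)] There are $k_1\in\OO_1$ and kernels $a$ such that $k=I_c(k)\varphi+k_1+X_ca$.
\item[(ii)] If $k$ is even, there are $h_1\in\OO_1$, $k_2\in\OO_2$ and odd kernels $b$ such that
\[
k=I_c(k)\check\varphi+(h_1-Sh_1)+k_2+X^R_cb .
\]
\end{itemize}
\end{lemma}

\begin{proof}
For a kernel $g$ put $\bar g(m)=\int g\,dt$. By Lemma \ref{l:tang}, $g-\bar g(m)\kappa(t)$ has the form $X_ca$. Since $\bar k\kappa-I_c(k)\varphi\in\OO_1$, this proves (i).

For (ii), let $g=\check k$ and write $\bar g(m)=I_c(k)+\sum_\alpha J_\alpha(c)m_\alpha+O(|m|^2)$. Put
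\[
h_0=\sum_\alpha\frac{J_\alpha(c)}{1-2^{d_\alpha}}\,m_\alpha\varphi\in\OO_1 .
\]
The $t$-integral of $h_0-Sh_0$ is $\sum J_\alpha m_\alpha+O(|m|^2)$, and that of $\varphi$ is $1+O(|m|^2)$. Thus $g-I_c(k)\varphi-(h_0-Sh_0)$ is the sum of an element of $\OO_2$ and of a kernel $X_ca$. Composing with the inversion and using \eqref{e:inv}, we get a decomposition of the required form. Taking the even part of each term replaces $b$ by its odd part.
\end{proof}

\begin{proposition}\label{p:corr}
There are an $N$-tuple $a$ of kernels, $\PP^*$-valued kernels $h_1\in\OO_1$ and $k_2\in\OO_2$, and $N$-tuples $a'$, $b$ of $\PP^*$-valued kernels with $b$ odd, such that, with $h=\partial_c\varphi-h_1$,
\begin{align}
\varphi-S\varphi&=p+X_ca,\label{e:id1}\\
h-Sh-\nabla a&=I_c(X_ca')\,\check\varphi+k_2+X^R_cb.\label{e:id2}
\end{align}
\end{proposition}

\begin{proof}
The kernel $\varphi-S\varphi-p=\psi(\delta_2m)(\kappa(t)-2^q\kappa(\delta_2t))$ is even and has zero $t$-integrals. Lemma \ref{l:tang} gives \eqref{e:id1}, and we may replace $a$ by its odd part. Differentiating in $c$ and putting $a'=\partial_ca$, we obtain
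\[
k:=\partial_c\varphi-S\partial_c\varphi-\nabla a=\partial_cp+X_ca' .
\]
The kernel $k$ is even, and $I_c(k)=I_c(X_ca')$ because $\partial_cp\in\OO_1$. Now apply Lemma \ref{l:dec}(ii) to $k$.
\end{proof}

\section{A monotonicity formula}\label{s:mono}

Let $\lambda,\tau,\sigma$ be as in Theorem \ref{t:currents}. For a kernel $k$, a point $y$, an integer $j$ and $c\in U$ we set
\[
\av{k}_{y,j,c}=2^{jq}\int k^c\big(\delta_{2^j}(y^{-1}x)\big)\,d\lambda(x),\qquad
[k]_{y,j,c}=2^{jq}\int k^c\big(\delta_{2^j}(y^{-1}x)\big)\,(\tau(x)-c)\,d\lambda(x).
\]
The second expression is a number if $k$ is $\PP^*$-valued. We omit the indices when they are clear. Replacing $j$ by $j+1$ amounts to replacing $k$ by $Sk$. Moreover, for $\xi\in V_1$ and with $X_\xi$ acting on $y$,
\begin{equation}\label{e:rules}
r_jX_\xi\av{k}=-\av{X^R_\xi k},\qquad r_jX_\xi[k]=-[X^R_\xi k],\qquad\partial_c[k]=[\partial_ck]-\av{k}.
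\end{equation}

Only finitely many kernels occur in this section, and they are built from $\varphi$ without reference to $\lambda$. We fix the constants as follows.
\begin{itemize}
\item $\Lambda\ge5$ is so large that all these kernels are supported in $B(0,\Lambda-3)$.
\item $A$, $j_*$, $e_j$ and $\lambda_j$ are given by Lemma \ref{l:osc}, and $M_j=2^{jq}\lambda_j$.
\item $\rho\in(0,1]$ is so small that $\varphi^c\ge\kappa(0)/2$ on $B(0,\rho)$ for all $c\in U$. Any smaller value is also allowed.
\item $L$ is a positive integer with $2^L\rho\ge3A$.
\end{itemize}
Implicit constants may depend on these data, on $\|\tau\|_\infty$ and on the constant $D$ of the next definition, but not on $y$ or $j$.

\begin{definition}
A scale $j$ is \emph{$D$-doubling} at $y$ if $\lambda(B(y,3Ar_j))\le D\,\lambda(B(y,\rho r_j/4))$.
\end{definition}

For a ball $B=B(z,r)$ of positive measure, let $\tau_B$ be the average of $\tau$ with respect to $\eta_B\lambda$, where $\eta_B=\min\{1,(2-d(z,\cdot)/r)^+\}$. For $y\in\supp\lambda$ put $c_j=\tau_{B(y,r_j)}$; from now on the index of $c$ refers to the scale, unless it is called $i$. When $\tau(y)$, respectively $c_j$, belongs to $U$, we define
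\[
\omega_j=\av{\varphi}_{y,j,\tau(y)},\qquad W_j=\av{\varphi}_{y,j,c_j}+[h]_{y,j,c_j},\qquad P_j=\av{p}_{y,j,c_j}/W_j,
\]
\[
\beta_j^2=\frac1{\lambda_j}\int_{B(y,\Lambda r_j)}\big|m^{c_j}\big(\delta_{2^j}(y^{-1}x)\big)\big|^2d\lambda(x).
\]
We define $\alpha_j$ in the same way as $\beta_j$, integrating over $B(y,\rho r_j)$ instead.

\begin{proposition}\label{p:mono}
For every $D\ge1$ there are Borel functions $f_j$ such that $\sum_jf_j$ converges $\lambda$-almost everywhere and the following holds. For $\lambda$-almost every $y$ with $\tau(y)$ in the interior of $U$, and all large $j$ which are $D$-doubling at $y$, we have $c_j,c_{j+1}\in U$ and
\begin{gather}
|c_{j+1}-c_j|+|f_j|\lesssim e_j,\qquad W_j\approx M_j,\qquad \frac{W_j}{\omega_j}=1+o(1),\qquad\frac{W_{j+1}}{\omega_{j+1}}=1+o(1),\label{e:easy}\\
\frac{W_{j+1}-W_j}{W_j}=-P_j+f_j+O\big(e_j(\beta_j+e_j)\big).\label{e:mono}
\end{gather}
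\end{proposition}

\begin{proof}
We consider points $y\in\supp\lambda$ at which $e_j\to0$ and Lemma \ref{l:leb} holds for $\tau$. For a large $D$-doubling scale $j$ we write $e,\beta,M$ for $e_j,\beta_j,M_j$, and we assume $e\le1$.

\smallskip
\textbf{Step 1: linear estimates.} Testing \eqref{e:osc1} with the weights $\eta_B$ shows that $c_j$ and $c_{j+1}$ are within $O(e)$ of $c_*$. By Lemma \ref{l:leb} they tend to $\tau(y)$ along the doubling scales, so they lie in $U$. Let $c\in U$ be any point with $|c-c_*|\lesssim e$. Then $\av\varphi\approx\av{S\varphi}\approx M$, and $|m^c-m^{c_j}|\lesssim e$ on $B(0,\Lambda)$. From \eqref{e:osc1}, \eqref{e:osc2} and the Cauchy--Schwarz inequality we get
\begin{equation}\label{e:lin1}
|[k]|\lesssim eM,\qquad|[k]|\lesssim e(\beta+e)M\ \text{ if }k\in\OO_2,\qquad|\av k|\lesssim(\beta+e)M\ \text{ if }k\in\OO_1 .
\end{equation}
This gives the assertions on $W_j$ and $W_{j+1}$ in \eqref{e:easy}. For an $N$-tuple $g$ of kernels, \eqref{e:pde} and \eqref{e:sigma} give
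\begin{equation}\label{e:lin2}
\av{X_cg}+[\nabla g]=O(e^2M).
\end{equation}
In particular $\av{X_cg}=O(eM)$. By Lemma \ref{l:dec}(i) it follows that
\begin{equation}\label{e:lin3}
\av k=I_c(k)\av\varphi+O((\beta+e)M).
\end{equation}
Taking $k=X_cg$, we find $I_c(X_cg)=O(\beta+e)$. By \eqref{e:inv} we have $I_c(X^R_cg)=-I_c(X_c\check g)$, and we can use \eqref{e:lin3} again. Since also $I_c(b)=0$, we obtain
\begin{equation}\label{e:lin4}
|I_c(X_cg)|\lesssim\beta+e,\qquad|\av{X^R_cg}|\lesssim(\beta+e)M,\qquad|\av b|\lesssim(\beta+e)M .
\end{equation}

\smallskip
\textbf{Step 2: the increment of $W_j$.} Let $\widetilde W(c)=\av{S\varphi}+[Sh]$, computed at $(y,j,c)$, so that $W_{j+1}=\widetilde W(c_{j+1})$. By \eqref{e:rules} and the definition of $h$,
\[
\partial_c\widetilde W=\av{Sh_1}+[S\partial_ch]=O((\beta+e)M)
\]
on the segment from $c_j$ to $c_{j+1}$. Hence $W_{j+1}=\widetilde W(c_j)+O(e(\beta+e)M)$. At $c=c_j$, formulas \eqref{e:id1} and \eqref{e:lin2} give
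\[
W_j-\widetilde W(c_j)=\av p+\av{X_ca}+[h-Sh]=\av p+[h-Sh-\nabla a]+O(e^2M).
\]
We insert \eqref{e:id2}. By \eqref{e:lin1} and \eqref{e:lin4}, its first two terms contribute $O(e(\beta+e)M)$. As $W_j=(1+O(e))\av\varphi$, we conclude that
\begin{equation}\label{e:step2}
\frac{W_{j+1}-W_j}{W_j}=-P_j-\frac{[X^R_cb]}{\av\varphi}\Big|_{c=c_j}+O(e(\beta+e)).
\end{equation}

\smallskip
\textbf{Step 3: construction of $f_j$.} In this step $j\ge j_*$ is arbitrary. Take a maximal $\rho r_j/8$-separated set and the balls $B=B(z,\rho r_j/2)$ centred at its points. Let $\{\chi_B\}$ be a smooth partition of unity, with $\chi_B$ supported in $B(z,\rho r_j/4)$ and with horizontal derivatives of order $l$ of size $O(2^{jl})$. Call $B$ \emph{admissible} if
\[
0<\lambda(B(z,2Ar_j))\le D\lambda(B)\qquad\text{and}\qquad\tau_B\in U .
\]
For admissible $B$ define an $N$-tuple of smooth functions, and its derivative, by
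\[
F_B(x)=\chi_B(x)\,\frac{[b]_{x,j,\tau_B}}{\av\varphi_{x,j,\tau_B}},\qquad g_B=r_j\,X_{\tau_B}F_B .
\]
Let $f_j$ be the sum of the $g_B$ over the admissible balls, and let $\varepsilon_B$ be the infimum of $e_j$ on $B\cap\supp\lambda$.

Let $y'\in B\cap\supp\lambda$. Then $\lambda_j(y')\le D\lambda(B)$, and $|\tau_B-c_*(y',j)|\lesssim e_j(y')$ by \eqref{e:osc1}. For $x\in B$ we have $B\subset B(x,\rho r_j)$, so the denominator of $F_B$ is comparable to $2^{jq}\lambda(B)$. By \eqref{e:rules} and \eqref{e:osc1} at $y'$, the horizontal derivatives of $F_B$ of order $l\le2$ are $O(2^{jl}e_j(y'))$. Since $y'$ is arbitrary,
\[
|g_B|\lesssim\varepsilon_B,\qquad\Lip(g_B)\lesssim2^j\varepsilon_B,\qquad\Lip(r_j\nabla F_B)\lesssim2^j\varepsilon_B .
\]
In particular $|f_j|\lesssim e_j$ on $\supp\lambda$. Also $|F_B|\lesssim1$, because $\tau$ is bounded. By \eqref{e:pde},
\[
\int g_B\,d\lambda=-\int r_j\nabla F_B\,(\tau-\tau_B)\,d\lambda-r_j\int F_B\cdot d\sigma .
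\]
Using \eqref{e:osc1} and \eqref{e:sigma} at $y'$ and taking the infimum again, we get $|\int g_B\,d\lambda|\lesssim\varepsilon_B^2\lambda(B)$. The balls of each generation have bounded overlap, so
\[
\sum_j\sum_B\varepsilon_B^2\lambda(B)\lesssim\sum_j\int e_j^2\,d\lambda<\infty .
\]
By Lemma \ref{l:atoms}, $\sum_jf_j$ converges almost everywhere.

\smallskip
\textbf{Step 4: identification of $f_j$.} We return to the point $y$ and the large doubling scale $j$. If $y\in\supp\chi_B$, then $B(y,\rho r_j/4)\subset B$ and $B(z,2Ar_j)\subset B(y,3Ar_j)$. Moreover $\tau_B$ is close to $\tau(y)$ by Lemma \ref{l:leb}. So $B$ is admissible, and $|\tau_B-c_*|\lesssim e$. By \eqref{e:rules}, with $c=\tau_B$,
\[
g_B(y)=-\chi_B\frac{[X^R_cb]}{\av\varphi}+\sum_i(r_jX_{c_i}\chi_B)\frac{[b_i]}{\av\varphi}+\chi_B\sum_i\frac{[b_i]\,\av{X^R_{c_i}\varphi}}{\av\varphi^2}.
\]
The last term is $O(e(\beta+e))$ by \eqref{e:lin1} and \eqref{e:lin4}.

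Consider the first two terms as functions of $c$ on the segment from $\tau_B$ to $c_j$. Their derivatives are $O(\beta+e)$. Indeed, for $k=b_i$ and $k=X^R_cb$ we have $[k]=O(eM)$ and
\[
\partial_c[k]=[\partial_ck]-\av k=O((\beta+e)M),
\]
while the remaining factors have bounded derivatives after normalisation by $M$. We may therefore replace $\tau_B$ by $c_j$, at the cost of $O(e(\beta+e))$. Summing over $B$ and using $\sum_B\chi_B\equiv1$, we find
\[
f_j(y)=-\frac{[X^R_cb]}{\av\varphi}\Big|_{c=c_j}+O(e(\beta+e)).
\]
Together with \eqref{e:step2} this proves \eqref{e:mono}.
\end{proof}

We record three complements, valid at almost every $y$ with $\tau(y)$ in the interior of $U$.

First, $\beta_j\lesssim1$ and $|P_j|\lesssim\beta_j^2$ at doubling scales. If $j$ is large and all the scales $j-L,\dots,j$ are $D$-doubling, then
\begin{equation}\label{e:ab}
\beta_j^2\lesssim\alpha_{j-L}^2+e_{j-L}^2+\dots+e_{j-1}^2 .
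\end{equation}
Indeed $B(y,\Lambda r_j)\subset B(y,\rho r_{j-L})$, $\lambda_{j-L}\lesssim\lambda_j$, $|m(z)|\le2^{sL}|m(\delta_{2^{-L}}z)|$, and $|c_j-c_{j-L}|$ is controlled by \eqref{e:easy}.

Second, we can freeze $c=\tau(y)$. By \eqref{e:id1}, \eqref{e:pde}, \eqref{e:sigma} and Lemma \ref{l:leb}, at all scales, doubling or not,
\begin{equation}\label{e:crude}
\omega_{j+1}=\omega_j-\av p_{y,j,\tau(y)}+o(M_j).
\end{equation}

Third, we need to keep track of the non-doubling scales. Put $\gamma=2^{-Q-1}$ and define
\[
Z_{j_*}=\omega_{j_*},\qquad Z_j=\max\{\omega_j,\gamma Z_{j-1}\}\quad\text{for }j>j_* .
\]
We call $j$ a \emph{drop} if $Z_j>\omega_j$, and we call $j$ \emph{regular} if there is no drop in $[j-L,j+L]$. For large $j$,
\begin{equation}\label{e:MZ}
M_j\lesssim\omega_{j-L}\le\gamma^{-L}Z_j .
\end{equation}
If $j$ is regular, then $\omega_{j-L}\le\gamma^{-2L}\omega_{j+L}$. By the choice of $L$, this gives $\lambda(B(y,3Ar_j))\lesssim\lambda(B(y,\rho r_j/4))$. Hence there is $D$, independent of $y$, such that \emph{every large regular scale is $D$-doubling}. We use Proposition \ref{p:mono} with this $D$.

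\section{Existence of the density}\label{s:upper}

\begin{proof}[Proof of Theorem \ref{t:currents}(i)]
For each $q\ge1$, the set $\{c:q(c)=q\}$ is covered by the interiors of countably many of the balls $U$ of Section \ref{s:kernels}. So it suffices to consider almost every $y$ such that $q(\tau(y))=q$ and $\tau(y)$ lies in the interior of a given $U$.

We take for $\psi$ a non-increasing function of $|m|$ which equals $1-|m|^2$ near the origin. Since $|\delta_2m|\ge2|m|$, we have $p\ge0$. For small $\rho$ we also have $p\gtrsim|m|^2$ on $B(0,\rho)$. Hence $P_j\gtrsim\alpha_j^2$ at large doubling scales.

\smallskip
\textbf{Step 1: the density ratio converges.} At $y$ we may assume that $\sum e_j^2<\infty$ and that $\sum f_j$ converges. We estimate the quantities
\[
\Delta_j=\log Z_{j+1}-\log Z_j-f_j .
\]
By \eqref{e:crude} and \eqref{e:MZ}, $\omega_{j+1}\le(1+o(1))Z_j$. Thus $\Delta_j\le o(1)$ for all $j$. If $j+1$ is a drop, then $j$ is not regular and $\Delta_j=\log\gamma+o(1)$.

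Let $[j_1,j_2]$ be an interval of large regular scales. Then $Z_j=\omega_j$ for $j_1\le j\le j_2+1$. By \eqref{e:easy}, \eqref{e:mono} and the inequality $\log(1+u)\le u$,
\[
\sum_{j=j_1}^{j_2}\Delta_j\le o(1)+\sum_{j=j_1}^{j_2}\big(-C^{-1}\alpha_j^2+Ce_j\beta_j+Ce_j^2\big),
\]
where $o(1)\to0$ as $j_1\to\infty$. For the first $L$ indices, $e_j\beta_j=o(1)$. For the others we use \eqref{e:ab} and Young's inequality. With a larger $C$, this gives
\[
\sum_{j=j_1}^{j_2}\Delta_j\le o(1)-C^{-1}\sum_{j=j_1}^{j_2}\alpha_j^2+C\sum_{j=j_1}^{j_2}e_j^2 .
\]

Fix a large $j_0$ and let $N_J$ be the number of drops in $(j_0,J]$. The interval $[j_0,J)$ contains $O(N_J+1)$ scales which are not regular, and $O(N_J+1)$ maximal intervals of regular scales. If $j_0$ is large enough, all the terms $o(1)$ add up to at most $\frac12|\log\gamma|(N_J+1)$. Since the partial sums of $\sum f_j$ are bounded, we obtain
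\begin{equation}\label{e:Z}
\log Z_J\le C(y)-\tfrac12|\log\gamma|\,N_J-C^{-1}\sum_{\substack{j_0\le j<J\\ j\text{ regular}}}\alpha_j^2 .
\end{equation}

If the right-hand side tends to $-\infty$, then $M_j\to0$ by \eqref{e:MZ}, and the theorem holds at $y$ with $\theta(y)=0$. Otherwise all large scales are regular and $\sum\alpha_j^2<\infty$. Then $\sum\beta_j^2<\infty$ by \eqref{e:ab}. By \eqref{e:mono}, the numbers $u_j=W_{j+1}/W_j-1$ differ from $f_j$ by the terms of an absolutely convergent series. Thus $\sum u_j$ converges and $\sum u_j^2<\infty$. It follows that $W_j$, and hence $\omega_j$, converges to a limit $\omega\in(0,\infty)$.

\smallskip
\textbf{Step 2: the blow-ups converge.} Suppose that the second case occurs, and let $c=\tau(y)$. The sequence $M_j$ is bounded, so the measures $2^{jq}T_{y,r_j}\lambda$ are locally uniformly bounded. Let $\nu$ be a limit of a subsequence.

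By \eqref{e:crude}, $\av p_{y,j,c}\to0$. Hence $\av{|m|^2\mathbf 1_{B(0,\rho)}}_{y,j,c}\to0$. Shifting $j$, the same holds with any radius in place of $\rho$. So $\nu$ is concentrated on $\{m=0\}=V(c)$. Next, \eqref{e:pde}, \eqref{e:sigma} and Lemma \ref{l:leb} give $\int X_cg\,d\nu=0$ for all $g\in C_c^\infty(\GG;\R^N)$. By Lemma \ref{l:dec}(i),
\[
\int k\,d\nu=I_c(k)\int\varphi^c\,d\nu=\omega\,I_c(k)\qquad\text{for all }k\in C_c^\infty(\GG).
\]
Thus the whole sequence converges to $\omega I_c$, which is a Haar measure of $V(c)$. For each $k$, the functions $u^qk\circ\delta_u$, $1\le u\le2$, form a compact family on which $I_c$ is constant. Therefore the convergence holds along all radii.
\end{proof}

\section{Tangent subgroups and positivity of the density}\label{s:lower}

\begin{proof}[Proof of Theorem \ref{t:currents}(ii)]
We localise to a ball $U$ as in Section \ref{s:upper}. This time we choose $\psi$ equal to $1+|m|^2$ near the origin. Then there is $m_0>0$ such that
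\begin{equation}\label{e:neg}
p\le-3|m|^2\kappa(t)\qquad\text{where }|m|\le m_0 .
\end{equation}
We take $\rho$ so small that $|m|\le m_0$ and $\kappa(t)\ge\kappa(0)/2$ on $B(0,\rho)$.

Let $y\in K$ be a point at which $V(\tau(y))$ is tangent to $K$. By tangency, $|m^{\tau(y)}(\delta_{2^j}(y^{-1}x))|=o(1)$ uniformly for $x\in K\cap B(y,2\Lambda r_j)$. By Lemma \ref{l:leb} applied to $\mathbf 1_K$, we may assume that $\lambda(B(y,\Lambda r_j)\setminus K)=o(\lambda_j)$.

\smallskip
\textbf{Step 1: all large scales are regular.} The two facts just stated give $\av p_{y,j,\tau(y)}=o(M_j)$. By \eqref{e:crude} and \eqref{e:MZ}, $\omega_{j+1}=\omega_j+o(Z_j)$. Hence, if $j$ is large and is not a drop, then $j+1$ is not a drop either.

It remains to exclude that all large $j$ are drops. In that case $\lambda(B(y,\rho r_j))\le C(y)\gamma^j$ for all large $j$. The support of $\lambda$ is covered by $O(2^{jQ})$ balls of radius $\rho r_j/2$, and $2^{jQ}\gamma^j\to0$. So such points $y$ form a null set.

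Consequently $c_j\to\tau(y)$ and $\beta_j\to0$.

\smallskip
\textbf{Step 2: the mass far from $K$.} The functions $m^c$ are uniformly Lipschitz on $B(0,2\Lambda)$. So there is $\iota>0$, independent of $y$, with the following property for large $j$: if $x\in B(y,\Lambda r_j)$ and $|m^{c_j}(\delta_{2^j}(y^{-1}x))|\ge m_0$, then $\dist(x,K)\ge\iota r_j$. By \eqref{e:neg},
\[
P_j\le-C^{-1}\alpha_j^2+CG_j(y),\qquad G_j(y):=\frac{\lambda(\{x\in B(y,\Lambda r_j):\dist(x,K)\ge\iota r_j\})}{\lambda(B(y,Ar_j))}.
\]
If $x\in B(y,\Lambda r_j)$, then $B(x,\Lambda r_j)\subset B(y,Ar_j)$. Fubini's theorem therefore gives
\[
\sum_j\int_KG_j\,d\lambda\le\sum_j\lambda(\{x:\iota r_j\le\dist(x,K)\le\Lambda r_j\})<\infty .
\]
We may thus assume that $\sum_jG_j(y)<\infty$.

\smallskip
\textbf{Step 3: conclusion.} The right-hand side of \eqref{e:mono} tends to zero, and its square is $O(\beta_j^4+e_j^2)$. Hence
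\[
\log\frac{W_{j+1}}{W_j}\ge C^{-1}\alpha_j^2+f_j-C\big(G_j+e_j\beta_j+e_j^2+\beta_j^4\big).
\]
We sum over $j$. By \eqref{e:ab}, Young's inequality and $\beta_j\to0$, the terms $e_j\beta_j$ and $\beta_j^4$ are absorbed by the terms $\alpha_j^2$, up to a bounded error. The series $\sum f_j$, $\sum G_j$ and $\sum e_j^2$ converge. So $\log W_j$ is bounded from below. Since $W_j\approx M_j$, we get $\theta(y)>0$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

We use the following consequence of Lemma \ref{l:leb}. If $g\in L^1(\lambda)$, then at almost every point $y$ where $r^{-q}T_{y,r}\lambda$ converges to a Radon measure $\nu$,
\begin{equation}\label{e:loc}
r^{-q}T_{y,r}(g\lambda)\rightharpoonup g(y)\nu .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:main}]
By Theorem \ref{t:source} we may assume that $\mu$ has compact support. Let $\zeta_i(x)$ be the orthogonal projection of the basis vector $\xi_i$ onto $V(\mu,x)\cap V_1$. Let $\mathbf T_i$ be the divergence-free measures which Theorem \ref{t:source} associates with the $\zeta_i$. Put
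\[
\lambda=\mu+\sum_i|\mathbf T_i|,\qquad\tau_i=\frac{d\mathbf T_i}{d\lambda},\qquad g=\frac{d\mu}{d\lambda}.
\]
Then \eqref{e:pde} holds with $\sigma=0$. At $\mu$-almost every $x$ we have $g(x)>0$ and $\tau_i(x)=g(x)\zeta_i(x)$, so $V(\tau(x))=V(\mu,x)$. The convergence of the blow-ups follows from Theorem \ref{t:currents}(i) and \eqref{e:loc}. Since $\Haar_V(B(0,r))=r^{q(x)}$ for $V=V(\mu,x)$, spheres centred at the origin are $\Haar_V$-null, and the density equals $\theta(x)$. Absolute continuity follows from the density theorems.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:rect}]
Statements (i) and (ii) are equivalent by Theorem \ref{t:main} and \eqref{e:loc}. The equivalence of (i) and (iii), and the last assertion, follow from the density theorems. Statement (iv) implies (i) by Theorem \ref{t:currents}(ii), applied to the measure $\lambda$ of the previous proof.

Assume (i). Almost all of $E$ is covered by countably many compact sets $K\subset E$, on each of which $\mu(B(x,r))\ge r^q/l$ for some $l\in\mathbb N$ and all $r\le1/l$. Let $x\in K$ satisfy the conclusion of Theorem \ref{t:main}. Let $K\ni y_i\to x$, and suppose that $\delta_{1/d(x,y_i)}(x^{-1}y_i)\to z$. Then $\theta(x)\Haar_{V(\mu,x)}$ charges every ball centred at $z$, so $z\in V(\mu,x)$. This proves (iv).
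\end{proof}

\begin{proof}[Proof of Corollary \ref{c:pde}]
Let $\lambda=|\boldsymbol\mu|$, $v=d\boldsymbol\mu/d\lambda$ and $\tau_i=\sum_j(A_jv)_i\xi_j$. Then \eqref{e:pde} holds with $\sigma=\A\boldsymbol\mu$. Moreover $V(\tau(x))=V_\A(v(x))$ has homogeneous dimension at least $q_\A$. By Theorem \ref{t:currents}(i), the $q_\A$-density of $\lambda$ exists and is finite almost everywhere. It is positive only where $q(\tau(x))=q_\A$ and $\theta(x)>0$. We conclude by the density theorems and \eqref{e:loc}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:PI}]
We identify the space with a closed set $K\subset\GG$ carrying a Radon measure $\mu$. By Theorem \ref{t:rect}, it suffices to show that $V(\mu,x)$ is tangent to $K$ almost everywhere. The argument is close to that of \cite{DK}.

By \cite{Cheeger}, $K$ is quasiconvex and is a Lipschitz differentiability space. By \cite[Theorem 6.6]{Bate}, almost all of $K$ is covered by countably many charts $(E,\phi)$, $\phi:K\to\R^l$, with the following property. The measure $\mu\res E$ has $l$ Alberti representations, along whose curves the derivative of $\phi$ lies in $C_1\setminus\{0\},\dots,C_l\setminus\{0\}$ respectively, where the $C_i$ are linearly independent cones.

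Let $\pi_1:\GG\to V_1$ be the horizontal projection. Let $D\pi_1(x):\R^l\to V_1$ be its differential in the chart, and let $H(x)=V(\mu,x)\cap V_1$. By the chain rule and the definition of the bundle, the subspace $D\pi_1(x)^{-1}H(x)$ contains a non-zero vector of each $C_i$, for almost every $x\in E$. So $D\pi_1(x)$ takes values in $H(x)$, and
\[
\dist\big(\pi_1(y)-\pi_1(x),H(x)\big)=o(d(x,y))\qquad\text{as }K\ni y\to x .
\]
Let $K\ni y_i\to x$ with $\delta_{1/d(x,y_i)}(x^{-1}y_i)\to z$. Join $x$ to $y_i$ by a curve in $K$ of length $O(d(x,y_i))$. A subsequence of the rescaled curves converges to a Lipschitz curve from $0$ to $z$ whose horizontal projection lies in $H(x)$. This curve is horizontal and has velocity in $H(x)$, so it stays in $V(\mu,x)$. Hence $z\in V(\mu,x)$.
\end{proof}

We close with an example for Corollary \ref{c:pde}. In the Heisenberg group $\HH^k$, let $\Omega=\sum_idx_i\wedge dy_i$ be the symplectic form on $V_1$. For $l\le k$, let $E^l$ be the quotient of $\bigwedge^lV_1^*$ by the multiples of $\Omega$. For $l<k$, Rumin's differential \cite{Rumin} maps $E^l$-valued functions to $E^{l+1}$-valued ones by $d_cT=\sum_j\xi_j^*\wedge X_jT$. The $E^l$-valued measures $T$ for which $d_cT$ is a measure are, by duality, the locally normal currents of dimension $2k+1-l$ of Rumin's complex.

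\begin{corollary}
Let $0\le l<k$ and let $T$ be such a current. Then $|T|\ll\Haus^{2k+2-l}$, and the part of $|T|$ with positive upper $(2k+2-l)$-density is $(2k+2-l)$-rectifiable.
\end{corollary}

\begin{proof}
For $v\in E^l\setminus\{0\}$, the horizontal layer of $V_{d_c}(v)$ is the annihilator of
\[
N(v)=\{\eta\in V_1^*:\eta\wedge v=0\text{ in }E^{l+1}\}.
\]
After complexification, $E^l$ is an irreducible module of the symplectic group, with highest weight vector $v_0=dx_1\wedge\dots\wedge dx_l$. The function $\dim N$ is invariant and upper semicontinuous on the projective space of $E^l$, and the closure of every orbit contains the line through $v_0$. Hence $\dim N(v)\le\dim N(v_0)$.

The space $N(v_0)$ is stable under a Borel subgroup, so it belongs to the flag defined by $dx_1,\dots,dx_k,dy_k,\dots,dy_1$. It contains $dx_1,\dots,dx_l$ but not $dx_{l+1}$. So it has dimension $l$.

The horizontal layer of $V_{d_c}(v)$ therefore has dimension at least $2k-l>k$. It is not isotropic, so $V_{d_c}(v)$ contains the centre. Thus $q_{d_c}=2k+2-l$, the minimum being attained at $v_0$.
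\end{proof}

\appendix
\section{Martingale estimates for non-doubling measures}

\begin{proof}[Proof of Lemma \ref{l:leb}]
By the $5r$-covering lemma, the maximal operator
\[
g\mapsto\sup_{r<1}\frac1{\lambda(B(y,5r))}\int_{B(y,r)}|g|\,d\lambda
\]
is of weak type $(1,1)$. The statement holds for continuous functions, which are dense in $L^1(\lambda)$.
\end{proof}

The other two lemmas use a random filtration. For each $l\ge0$ enumerate a maximal $r_l/4$-separated set $\{z_i\}$, and choose $R$ uniformly in $[r_l/4,r_l/2]$. The sets $B(z_i,R)\setminus\bigcup_{i'<i}B(z_{i'},R)$ form a partition of $\GG$. A ball $B(y,u)$ with $u\le r_l$ can meet two of these sets only if $|d(y,z_i)-R|\le u$ for one of the boundedly many $z_i$ near $y$.

Let $\mathcal D_l$ be the common refinement of the partitions of levels $0,\dots,l$. The $\mathcal D_l$ are nested, their cells have diameter at most $r_l$, and
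\begin{equation}\label{e:cut}
\mathbb P\big(B(y,u)\text{ is not contained in a cell of }\mathcal D_l\big)\le C_0\,u/r_l .
\end{equation}
Let $E_l$ be the conditional expectation with respect to $\lambda$ and $\mathcal D_l$, with $E_l=0$ for $l<0$. Put $D_l=E_{l+1}-E_l$. Then $E_lg\to g$ in $L^2(\lambda)$ for every $g\in L^2(\lambda)$. The symbol $\mathbb E$ denotes the expectation over the random partitions.

\begin{proof}[Proof of Lemma \ref{l:osc}]
Choose $j_*$ with $C_0\Lambda2^{-j_*}\le1/4$, and let $A=5\Lambda+2^{j_*+1}$. For $j\ge j_*$ put
\[
\Sigma_j=\sum_{l\ge j-j_*}2^{j-l}E_{j-j_*}\big(|D_l\tau|^2\big),\qquad
e_j(y)^2=C_1\,\mathbb E\,\Sigma_j(y)+\frac{r_j|\sigma|(B(y,\Lambda r_j))}{\lambda(B(y,Ar_j))},
\]
where $C_1$ is a large constant. Then \eqref{e:sigma} holds. We have
\[
\sum_j\int\Sigma_j\,d\lambda\lesssim\sum_l\|D_l\tau\|_{L^2(\lambda)}^2\le\|\tau\|_{L^2(\lambda)}^2 .
\]
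Since $B(x,\Lambda r_j)\subset B(y,Ar_j)$ for $x\in B(y,\Lambda r_j)$, the integral of the second term of $e_j^2$ is at most $r_j|\sigma|(\GG)$. Hence $\sum_j\int e_j^2\,d\lambda<\infty$.

Fix $y$ and $j$. By \eqref{e:cut} and Markov's inequality, there is a realisation of the filtration for which $\Sigma_j(y)\le2\,\mathbb E\,\Sigma_j(y)$ and $B(y,\Lambda r_j)$ lies in a cell $\mathcal Q$ of $\mathcal D_{j-j_*}$. Note that $\mathcal Q\subset B(y,Ar_j)$. Let $c_*$ be the average of $\tau$ on $\mathcal Q$, and let $F=F_1F_2$. If $x$ and $x'$ lie in the same cell of $\mathcal D_l$, then
\[
|F(x)-F(x')|\le2^{j-l}(|F_1(x)|+|F_2(x')|).
\]
Thus $\|F-E_lF\|_{L^2(\mathcal Q)}\le2^{j-l}(\|F_1\|_{L^2}+\|F_2\|_{L^2})$. Therefore
\begin{align*}
\Big|\int F(\tau-c_*)\,d\lambda\Big|&=\Big|\sum_{l\ge j-j_*}\int_{\mathcal Q}(F-E_lF)\,D_l\tau\,d\lambda\Big|\\
&\le(\|F_1\|_{L^2}+\|F_2\|_{L^2})\sum_{l\ge j-j_*}2^{j-l}\|D_l\tau\|_{L^2(\mathcal Q)} .
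\end{align*}
By the Cauchy--Schwarz inequality, the last sum is $O\big(\lambda(\mathcal Q)^{1/2}\Sigma_j(y)^{1/2}\big)$. This gives \eqref{e:osc2} if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:atoms}]
Discard the terms with $\lambda(B(z,r_j))=0$. Subtract from $g_{j,z}$ the multiple of $\eta_{B(z,r_j)}$ which has the same integral. The coefficient is at most $\varepsilon_{j,z}$ in absolute value, and the subtracted terms are summable in $L^1(\lambda)$. So we may assume that $\int g_{j,z}\,d\lambda=0$, at the price of doubling the radii of the supports and the bounds. Put
\[
f_j=\sum_zg_{j,z},\qquad s_j=\sum_z\varepsilon_{j,z}^2\,\lambda(B(z,3r_j)).
\]
The balls $B(z,3r_j)$ have bounded overlap.

For $l\ge j$, the Lipschitz bound gives $\|D_lf_j\|_{L^2}^2\le\|f_j-E_lf_j\|_{L^2}^2\lesssim4^{j-l}s_j$. For $l<j$, we have $E_{l+1}g_{j,z}=0$ whenever $B(z,2r_j)$ lies in a cell of $\mathcal D_{l+1}$. By \eqref{e:cut},
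\[
\mathbb E\,\|D_lf_j\|_{L^2}^2\le\mathbb E\,\|E_{l+1}f_j\|_{L^2}^2\lesssim2^{l-j}s_j .
\]
Now $f_j=\sum_{i\in\mathbb Z}D_{j+i}f_j$, and for each fixed $i$ the functions $D_{j+i}f_j$ are martingale differences. Doob's inequality and the triangle inequality in $L^2(\mathbb P\otimes\lambda)$ give
\[
\Big\|\sup_{J'\ge J}\Big|\sum_{j=J}^{J'}f_j\Big|\,\Big\|_{L^2(\lambda)}\lesssim\sum_{i\in\mathbb Z}2^{-|i|/2}\Big(\sum_{j\ge J}s_j\Big)^{1/2}.
\]
The right-hand side tends to zero as $J\to\infty$, which proves the lemma.
\end{proof}

\end{document}
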